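\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{quest}[theo]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\HB}{\overline{\mathbb{H}}{}^4}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\vol}{vol}

\title{On closed hyperbolic $4$-manifolds with ground field $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\mathrm{SO}(4,1;\Q)$ contains cocompact lattices of $\mathrm{SO}(4,1;\R)$, in infinitely many commensurability classes. Hence there are closed hyperbolic $4$-manifolds with adjoint trace field $\Q$, and Godement's compactness criterion fails for quasi-arithmetic lattices in dimension $4$. The proof rests on a new cut-and-paste construction that disposes of all the cusps of an arithmetic manifold.
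\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $f$ be a rational quadratic form of signature $(n,1)$, and let $\HH^n$ be a sheet of the hyperboloid $f=-1$. For a subring $R\subset\R$, let $G(R)$ be the group of matrices over $R$ that preserve $f$ and $\HH^n$. Then $G(\R)$ is the isometry group of $\HH^n$, and $G(\Z)$ is a lattice in it. By Godement's criterion \cite{BHC,MT}, this lattice is cocompact exactly when $f$ is anisotropic over $\Q$. By Meyer's theorem, this never happens for $n\ge4$.

\begin{defn}[cf.~\cite{Vin67}]
A lattice of $G(\R)$ contained in $G(\Q)$ is called quasi-arithmetic with ground field $\Q$. It is properly quasi-arithmetic if it is not arithmetic.
\end{defn}

Quasi-arithmetic lattices, over any totally real field, were discovered by Vinberg \cite{Vin67} among reflection groups. They exist in all dimensions \cite{Ag06,BT,BHW}, and their covolumes are rational multiples of arithmetic ones \cite{Em}. One would like to know whether they also obey Godement's criterion. In the plane they do not \cite{Vin12,DK}, but Fuchsian groups can be deformed, while lattices in higher dimensions are rigid. Bogachev and Kolpakov asked whether quasi-arithmetic Coxeter polytopes with ground field $\Q$ are always non-compact for $n\ge4$ \cite[Question~7.3]{BK}. Behind this lies a more basic question: for $n\ge4$, does $G(\Q)$ contain \emph{any} cocompact lattice?

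To our knowledge this was open for every $n\ge4$. The constructions of Gromov and Piatetski-Shapiro \cite{GPS} and of \cite{Ag06,BT,BHW} cut arithmetic manifolds along hypersurfaces and reglue them, and they give closed manifolds by starting from closed ones. This excludes isotropic forms. The compact Coxeter $4$-polytopes of \cite{BDR} have $\sqrt5$ in their ground fields, and the recent $4$-dimensional examples with new trace fields \cite{Kol} are non-compact. We answer the question for $n=4$.

\begin{theo}\label{th:main}
Let $f$ be a rational quadratic form of signature $(4,1)$ that has Witt index $1$ over $\Q_p$ for some prime $p\not\equiv1\pmod4$. Then $G(\Q)$ contains a cocompact lattice of $G(\R)$. Moreover, every convex cocompact subgroup of $G(\Z)$ has a finite index subgroup that lies in such a lattice.
\end{theo}

The form $-x_0^2+x_1^2+\dots+x_4^2$ satisfies the hypothesis with $p=2$. So does, with the appropriate $p$, the sum of $-x_0^2$ and the norm form of any definite quaternion algebra ramified at a prime $p\not\equiv1\pmod4$.

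\begin{coro}\label{cor}
For each such $f$, the cocompact lattices contained in $G(\Q)$ are properly quasi-arithmetic and form infinitely many commensurability classes. In particular, there are closed hyperbolic $4$-manifolds with adjoint trace field $\Q$.
\end{coro}

Every other totally real field is the trace field of a closed arithmetic $4$-manifold, so all totally real fields occur. Our lattices contain reflections, but we do not claim that they are generated by them, and the question of \cite{BK} for polytopes remains open. The theorem shows that an affirmative answer cannot follow from quasi-arithmeticity alone.

The main tool is the following statement about groups of infinite covolume.

\begin{theo}\label{th:ends}
Let $f$ be as in Theorem~\ref{th:main}. There are a finite index subgroup $\Lambda\subset G(\Z)$ and a finite list of closed M\"obius $3$-orbifolds such that every convex cocompact subgroup of $\Lambda$ lies in a convex cocompact subgroup of $G(\Q)$ all of whose conformal boundary components are on the list.
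\end{theo}

It is used as follows. A suitable large cover of $\HH^4/\Lambda$ can be cut into convex parts without cusps, whose boundary is negligible compared with their volume. A counting version of Theorem~\ref{th:ends} replaces this boundary by a negligible number of standard ends. We then dig cavities in the interior, where there is plenty of room, and glue the ends to the walls of the cavities.

Several ingredients are borrowed. Reflecting in closed rational hypersurfaces, after arranging them by separability, is the idea of \cite{Ag06,BT,BHW}. Covering a skeleton by balls and reflecting in them goes back to \cite{GLT,Kap}. Lemma~\ref{lem:join} is Gitik's combination theorem \cite{Git}, with control of the limit set. Reducing a gluing problem to linear equations is a familiar device, cf.~\cite{Ag13}, and so is adding a large multiple of a standard object to gain positivity, cf.~\cite{Cal}.

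We fix terminology in \S\ref{sec:prel}. Theorem~\ref{th:ends} is proved in \S\ref{sec:ends}, and Theorem~\ref{th:main} with its corollary in \S\ref{sec:main}. Some questions are collected in \S\ref{sec:open}.

\section{Preliminaries}\label{sec:prel}

From now on $f$ and $p$ are as in Theorem~\ref{th:main}, and $f$ is scaled so that its bilinear form $(\cdot,\cdot)$ is integral. Hyperplanes and half-spaces are taken in the closed ball $\HB=\HH^4\cup\mathbb S^3$, and half-spaces are closed unless called open. The ideal points of a hyperplane form its \emph{sphere}. The \emph{chambers} of a family of hyperplanes, locally finite in $\HH^4$, are the closures in $\HB$ of its complementary regions.

A rational hyperplane $v^\perp$ is \emph{anisotropic} if $f|_{v^\perp}$ is anisotropic over $\Q$. Its stabiliser in $G(\Z)$ then acts cocompactly on $v^\perp\cap\HH^4$. Two anisotropic hyperplanes are never tangent at infinity, as the point of tangency would be rational. A family of hyperplanes is \emph{right-angled} if its members are anisotropic and any two of them are orthogonal or disjoint.

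A discrete group $\Gamma$ is \emph{convex cocompact} if it acts cocompactly on a non-empty closed convex subset of $\HH^4$. Equivalently, it acts cocompactly on $\HB\sm L(\Gamma)$, where $L(\Gamma)$ is the limit set \cite{Bow}. We put $\Omega(\Gamma)=\mathbb S^3\sm L(\Gamma)$.

\begin{theo}[\cite{BHW,MM}]\label{th:sep}
Any product $H_1\cdots H_s$ of geometrically finite subgroups of $G(\Z)$ is closed in the profinite topology of $G(\Z)$.
\end{theo}

The case $s=1$ is due to Bergeron, Haglund and Wise \cite{BHW}. The general case follows by \cite[Theorem~1.8]{MM}, because $G(\Z)$ is hyperbolic relative to virtually abelian subgroups, and its relatively quasiconvex subgroups are the geometrically finite ones \cite{Hru}.

Let $u_1,\dots,u_r$ represent the $G(\Z)$-orbits of \emph{cusps}, i.e.\ of rational isotropic lines. Choose three pairwise orthogonal integral vectors of positive norm in each $u_i^\perp$, and let $\cW$ be the set of all their $G(\Z)$-images. We view its elements as co-oriented hyperplanes.

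The group $\Lambda$ will be a principal congruence subgroup of $G(\Z)$. Its level exceeds $2f(w)$ for all $w\in\cW$ and is divisible by a power $p^k$ specified in \S\ref{sec:spheres}. Then $\Lambda$ is torsion-free, and its cusp stabilisers consist of translations. If $\gamma\in\Lambda$, $w\in\cW$, and the hyperplanes $w$ and $\gamma w$ meet, then $|(\gamma w,w)|\le f(w)$, and the congruence forces $(\gamma w,w)=f(w)$. Thus
\begin{equation}\label{eq:W}
\parbox{0.85\linewidth}{distinct members of a $\Lambda$-orbit in $\cW$ are disjoint in $\HH^4$, and those through a common cusp are parallel there, with the same co-orientation.}
\end{equation}

\begin{defn}
A piece is a compact Hausdorff space $\cN$ with an atlas whose charts are open subsets of chambers of finite right-angled families, and whose transition maps are locally given by elements of $G(\Q)$.
\end{defn}

Let $\partial_\infty\cN$ be the set of ideal points of $\cN$, and $\cN^\circ$ its complement. We regard the walls as mirrors. Then $\cN^\circ$ is a hyperbolic orbifold and $\partial_\infty\cN$ is a closed M\"obius orbifold. All isomorphisms of such objects are understood to be locally given by elements of $G(\Q)$.

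\begin{lemm}\label{lem:piece}
A connected piece $\cN$ has the form $(\HB\sm L(\Delta))/\Delta$ with $\Delta\subset G(\Q)$ convex cocompact. The mirrors of $\Delta$ form a right-angled family. If $Q$ is one of its chambers and $H$ is the stabiliser of $Q$, then $\cN^\circ=(Q\cap\HH^4)/H$, the group $H$ is convex cocompact, and $Q$ has finitely many $H$-orbits of walls. If the transition maps lie in $\Lambda$, one can take $H\subset\Lambda$.
\end{lemm}
\begin{proof}
A Cauchy sequence in $\cN^\circ$ subconverges in $\cN$, and not to an ideal point. So $\cN^\circ$ is complete, and $\cN^\circ=\HH^4/\Delta$ \cite[Chapter~13]{Rat}. Elements of $\Delta$ are products of transition maps and rational reflections. An ideal point of $\cN$ has a neighbourhood that is an open half-space modulo a finite reflection group, and this half-space lifts to a precisely invariant one. This gives an open embedding of the compact space $\cN$ in the connected space $(\HB\sm L(\Delta))/\Delta$, which must be onto. Hence $\Delta$ is convex cocompact.

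All isotropy groups are generated by commuting reflections. Thus the mirrors are right-angled, and $H$ acts freely and is the holonomy group of the underlying space of $\cN^\circ$. It acts cocompactly on the intersection of $Q$ with any $\Delta$-cocompact convex set. The finiteness of the set of orbits of walls follows from the compactness of $\cN$.
\end{proof}

If $\Delta$ is non-elementary, the \emph{truncation} of $\cN$ is the closed $1$-neighbourhood of the convex core of $\cN^\circ$. The \emph{ends} of $\cN$ are the components of the complement of the convex core. The end facing a component $\Omega_1/\Delta_1$ of $\partial_\infty\cN$ is the quotient by $\Delta_1$ of the union of all open half-spaces of $\HH^4$ whose ideal points lie in $\Omega_1$. Now $\Omega_1$ and $\Delta_1$ are the images of the developing map and of the holonomy of this component. Therefore
\begin{equation}\label{eq:ends}
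\parbox{0.85\linewidth}{an isomorphism between ideal boundary components of two pieces induces an isomorphism of their ends, which preserves the distance to the convex core.}
\end{equation}

\begin{lemm}\label{lem:chamber}
Let $H\subset\Lambda$ be convex cocompact, and let $\cA$ be a union of finitely many $H$-orbits of rational hyperplanes. Then $\cA$ is locally finite in $\HB\sm L(H)$. The stabiliser $H_Q$ of a chamber $Q$ is convex cocompact and acts cocompactly on $Q\sm L(H)$. If $\cA$ is right-angled, the quotient is a connected piece.
\end{lemm}
\begin{proof}
The family is locally finite in $\HH^4$ by integrality. Hence distinct translates $h_iV$ of a hyperplane have Euclidean diameters tending to $0$. They contain points of one $H$-orbit in $\HH^4$, so they accumulate only on $L(H)$. Thus a compact subset of $\HB\sm L(H)$ meets finitely many chambers. It follows that $H_Q$ acts cocompactly on $Q\cap X$ whenever $X\subset\HB\sm L(H)$ is closed, $H$-invariant and $H$-cocompact. Apply this to $X=\HB\sm L(H)$ and to a convex set $X\subset\HH^4$ meeting $Q$.
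\end{proof}

\section{Proof of Theorem~\ref{th:ends}}\label{sec:ends}

Given $\Gamma\subset\Lambda$, we shall cut $\Omega(\Gamma)$ by spheres into cells of finitely many types, reflect in small balls covering the vertices and edges, and close up the remaining openings between adjacent cells.

\subsection{Auxiliary results}

\begin{lemm}\label{lem:join}
Let $H_1,\dots,H_l\subset\Lambda$ be convex cocompact groups with limit sets in an open set $U\subset\HB$. Then they have finite index subgroups that generate a convex cocompact group with limit set in $U$.
\end{lemm}
\begin{proof}
By induction we may assume $l=2$. Fix $o\in\HH^4$ and put $J=H_1\cap H_2$. As $\Lambda$ is discrete, points at bounded distance from both $H_1o$ and $H_2o$ are at bounded distance from $Jo$. In particular, $J$ is convex cocompact. Given $T>0$, Theorem~\ref{th:sep} provides finite index subgroups $H_i'\subset H_i$ containing $J$ such that every element of $H_i'\sm J$ moves $o$ by at least $T$.

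Write $h\in\langle H_1',H_2'\rangle\sm J$ as $h_1\cdots h_m$, with factors taken alternately from $H'_1\sm J$ and $H'_2\sm J$, and with $\sum d(o,h_jo)$ minimal. Let $t$ be the Gromov product of $h_j^{-1}o$ and $h_{j+1}o$ at $o$. The points at distance $t$ from $o$ on the two geodesics are boundedly close to each other and to $H_1o$ and $H_2o$. So both are within $c$ of a point $go$ with $g\in J$, where $c$ is independent of $T$. Replacing $h_j,h_{j+1}$ by $h_jg,\,g^{-1}h_{j+1}$ changes the sum by at most $2c-2t$, whence $t\le c$.

For large $T$, the broken line $o,h_1o,h_1h_2o,\dots,ho$ is therefore at Hausdorff distance at most $c'$ from $[o,ho]$, with $c'$ independent of $T$. So the orbit of $o$ is quasiconvex, and the group is convex cocompact. Moreover, $[o,ho]$ passes within $c'$ of $h_1o$, a point of $H_1o\cup H_2o$ at distance at least $T$ from $o$. For large $T$ this places the limit set in $U$.
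\end{proof}

The next lemma closes up an opening. It replaces a region $P\cap O$, through which the two sides of a sphere communicate, by a region $\Pi$ in which they do not.

\begin{lemm}\label{lem:plug}
Let $\{S,V_1,\dots,V_q\}$ be a right-angled family with every $V_i$ orthogonal to $S$. Let $S^\pm$ be the half-spaces bounded by $S$, and let $P$ be a chamber of $\{V_i\}$. Let $O\subset\HB$ be an open set whose frontier $\partial O$ contains no ideal point of $P\cap S$, and let $\Lambda'\subset\Lambda$ have finite index.

Then there is a connected piece $\cN$ with transition maps in $\Lambda'$, having a neighbourhood of $P\sm O$ in $P$ as one of its charts, with the following property. The set of ideal points of $\Pi=\cN\sm(P\sm O)$ is a disjoint union of two open subsets $\Pi^+$ and $\Pi^-$, and the ideal points of $P\cap O\cap S^\pm$ close enough to $\partial O$ belong to $\Pi^\pm$.
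\end{lemm}
\begin{proof}
\emph{A barrier.} The set $F$ of ideal points of $P\cap S\cap O$ is compact. Choose an open set $O_1\supset F$ with closure in $O$. The ideal points of $\partial O_1\cap P\cap S^+$ form a compact subset of $U=O\sm S^-$. By weak approximation, anisotropic hyperplanes are dense among all hyperplanes. So we can cover this compact set by finitely many open half-spaces, with closures in $U$, bounded by anisotropic hyperplanes $D_j$. Let $P_0$ be the complement of these open half-spaces in $P\cap S^+$, and fix an interior point $o\in\HH^4$ of $P_0$. The set $\Theta=\partial O_1\cap P_0$ is compact and has no ideal points.

We may shrink $\Lambda'$ so that the $\Lambda'$-translates of $S$ and the $V_i$ form a right-angled family. Indeed, let $v,v'$ be integral normals of two of these hyperplanes, and let $\gamma$ lie in a deep congruence subgroup. If $\gamma v^\perp$ meets $v'^\perp$, then $(\gamma v,v')=(v,v')$ as in \eqref{eq:W}. So either this number is $0$, or $v=v'$. In the second case $\gamma v-v$ is an isotropic vector of $v^\perp$, hence zero.

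Apply Lemma~\ref{lem:join} to the stabilisers of the $D_j$ in $\Lambda'$. We get a convex cocompact group $H\subset\Lambda'$ whose limit set lies in $U$ and contains the spheres of all the $D_j$. Choose a compact set $X\subset\HB\sm L(H)$, star-shaped about $o$, that contains $\Theta$ and a neighbourhood of $\HB\sm U$. Let $\cA=H\cdot\{S,V_i,D_j\}$. By Lemma~\ref{lem:chamber}, after intersecting $H$ with a congruence subgroup we may assume that $hX\cap X=\varnothing$ for $h\ne1$, and that no member of $\cA$ other than $S,V_i,D_j$ meets $X$.

Let $Q_0$ be the chamber of $\cA$ containing $o$, and let $Q\supset Q_0$ be the chamber of $H\cdot\{S,V_i\}$ containing $o$. Let $H_0\subset H_Q$ be their stabilisers in $H$. As $X$ is star-shaped,
\[
Q_0\cap X=P_0\cap X,\qquad Q\cap X=P\cap S^+\cap X.
\]

\emph{A two-colouring.} Let $\epsilon$ be the indicator function of $O_1$. On $P_0$ it is locally constant away from $\Theta$. For $x\in Q_0\sm L(H)$ put
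\[
c(x)=\sum_{h\in H_0}\bigl(\epsilon(h^{-1}x)-\epsilon(h^{-1}o)\bigr)\bmod2.
\]
The term of $h$ vanishes unless $[o,x]$ meets $h\Theta$. So the sum is locally finite, $c$ is locally constant on ideal points, and $c=\epsilon-\epsilon(o)$ on $Q_0\cap X$. Reindexing the sum gives $c(hx)=c(x)+c(ho)$ for $h\in H_0$. Hence $\chi(h)=c(ho)$ is a homomorphism $H_0\to\Z/2$. By Lemma~\ref{lem:chamber} and Theorem~\ref{th:sep}, there is a finite index subgroup $A\subset H_Q$ with $A\cap H_0=\ker\chi$.

Let $I$ be the set of ideal points of $Q\sm L(H)$. It misses all translates of the $D_j$, since their spheres lie in $L(H)$. So the chambers of $\cA$ contained in $Q$ partition $I$ into open subsets. The set
\[
T=\{x\in I\cap Q_0: c(x)=1-\epsilon(o)\}
\]
is invariant under $A\cap H_0$. Therefore $AT$ is open and closed in $I$, and $AT\cap Q_0=T$. Note that $F\subset T$ and $T\cap X\subset O_1$.

\emph{The piece.} The set $Q\cap X$ embeds in the piece $(Q\sm L(H))/A$. Let $\cN$ be obtained by attaching $P\cap S^-$ to this piece along the facet $P\cap S$. Then $P\cap\operatorname{int}X$ is a chart of $\cN$. The set $\partial_\infty\cN$ is the union of three closed subsets: $F_1=AT/A$, $F_2=(I\sm AT)/A$, and the set $F_3$ of ideal points of $P\cap S^-$. We have $F_1\cap F_2=\varnothing$, and $F_2\cap F_3\subset P\sm O$ because $F\subset T$. Put $\Pi^-=\Pi\cap(F_1\cup F_3)$ and $\Pi^+=\Pi\cap F_2$. Ideal points of $P\cap S^-$ lie in $F_3$. Ideal points of $P\cap S^+$ near $\partial O$ lie in $(Q_0\cap X)\sm O_1$, and hence in $F_2$.
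\end{proof}

\subsection{Arrangements of spheres}\label{sec:spheres}
By a \emph{pair} $(\Gamma,C)$ we mean a subgroup $\Gamma\subset\Lambda$ with a non-empty closed convex set $C\subset\HH^4$ on which it acts cocompactly. The data chosen in the next three steps depend only on $f$ and $p$.

\smallskip
\emph{Local conditions at $p$.} Over $\Q_p$ we have $f\cong\langle1,-1\rangle\oplus g$, where $g$ is anisotropic of determinant $d$, say. So $f\cong\langle-d\rangle\oplus f_0$, where $f_0=\langle d\rangle\oplus g$ is the unique anisotropic quaternary form, the norm form of the quaternion division algebra. Call a vector $v$, or its line, \emph{good} if $f(v)\in-d(\Q_p^\times)^2$. This is an open condition. By Witt cancellation, a good rational vector of positive norm defines an anisotropic hyperplane.

Since $p\not\equiv1\pmod4$, the division algebra contains the field $\Q_p(\sqrt{-1})$. Hence $f_0\cong-df_0$ contains $\langle-d,-d\rangle$. Thus $\Q_p^5$ has an orthogonal basis $e_1,\dots,e_5$ with $e_1,e_4,e_5$ good. Fix a good vector $e_5'=e_5+te_3$ with $t\ne0$. In the Grassmannians of $\Q_p^5$, choose compact open neighbourhoods $\cU$, $\cU'$, $\cU_2$, $\cU_3$ of $\langle e_5\rangle$, $\langle e_5'\rangle$, $\langle e_1,e_2\rangle$, $\langle e_1,e_2,e_3\rangle$ such that:
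\begin{itemize}
\item[\textbf{(P1)}] all lines in $\cU\cup\cU'$ are good, and $(E+\ell+\ell')^\perp$ is a good line for all $E\in\cU_2$, $\ell\in\cU$, $\ell'\in\cU'$;
\item[\textbf{(P2)}] $E^\perp$ contains a line from $\cU$ if $E\in\cU_3$, and lines from both $\cU$ and $\cU'$ if $E\in\cU_2$.
\end{itemize}
Here \textbf{(P1)} holds for small neighbourhoods because $e_4$ is good. Then \textbf{(P2)} is achieved by shrinking $\cU_2$ and $\cU_3$.

\smallskip
\emph{Frames.} Let $K=\mathrm O(f,\Z_p)$, and let $K_j$ be its principal congruence subgroup of level $p^j$. Let $T_i\cong\Z^3$ be the group of translations in $G(\Z)$ fixing $u_i$. Choose $a_i\in G(\Q)$ that acts as a dilation $x\mapsto\lambda x$, $\lambda>1$, in an upper half-space model with $u_i=\infty$. Taking $\lambda$ to be $p$-adically close to $1$, we have $a_i\in K$.

A torsion-free convex cocompact group $\Gamma\subset G(\Z)$ acts freely on the cusps. So for every cusp $\xi$ in the orbit of $u_i$ we can fix $\gamma_\xi\in G(\Z)$ taking $u_i$ to $\xi$, in such a way that $\gamma_{\gamma\xi}=\gamma\gamma_\xi$ for $\gamma\in\Gamma$. The \emph{frames} of $\Gamma$ are the elements of $G(\Z)$ and the elements
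\[
\gamma_\xi a_i^jt,\qquad j\ge1,\quad t\in T_i.
\]
They form a $\Gamma$-invariant subset of $G(\Q)\cap K$. Fix $o\in\HH^4$. There are a number $r_0$ and finite sets $\Phi_\rho$, $\rho>0$, all independent of $\Gamma$, such that:
\begin{itemize}
\item[\textbf{(F1)}] every point of $\HH^4$ is within $r_0$ of $go$ for some frame $g$;
\item[\textbf{(F2)}] if $g,g'$ are frames and $d(go,g'o)\le\rho$, then $g^{-1}g'\in\Phi_\rho$.
\end{itemize}
Indeed, the points $a_i^jto$ are coarsely dense in a horoball at $u_i$, which gives \textbf{(F1)}. In \textbf{(F2)}, if both frames belong to the same cusp, then $g^{-1}g'=t^{-1}a_i^{j'-j}t'$ with $|j'-j|$ bounded. Otherwise the exponents themselves are bounded, because a frame with a large exponent moves $o$ deep into its own horoball. In both cases $g^{-1}g'$ has bounded denominators and bounded entries.

\smallskip
\emph{Half-spaces.} A unit tangent vector determines the half-space into which it points orthogonally. Fix an invariant metric on the unit tangent bundle and a small absolute constant $\eta>0$. Let $\nu_1,\dots,\nu_l$ be an $\eta$-dense set of unit vectors over the ball of radius $r_0$ about $o$. Put $\Phi=\Phi_{2r_0+100}$, and choose $k_0$ with $\Phi\cap K_{k_0}=\{1\}$.

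A \emph{label} is an element $\alpha$ of $\{1,\dots,l\}\times K/K_{k_0}$. Choose distinct small numbers $t_\alpha\in\Q_p$, and small compact open neighbourhoods $\cO_\alpha$ of the vectors $e_1+t_\alpha e_2+t_\alpha^2e_3$. We may then assume:
\begin{itemize}
\item[\textbf{(P3)}] all vectors in $\cO_\alpha$ are good, and two (three) vectors taken from sets $\cO_\alpha$ with distinct labels span a member of $\cU_2$ (of $\cU_3$).
\end{itemize}
Choose $k\ge k_0$ such that $K_k$ preserves each of $\cO_\alpha,\cU,\cU',\cU_2,\cU_3$. This is the exponent in the definition of $\Lambda$.

For each $i\le l$ and $\kappa\in K/K_k$, use weak approximation to choose a rational vector $v_{i,\kappa}$ with two properties. First, $\kappa v_{i,\kappa}\subset\cO_\alpha$, where $\alpha=(i,\kappa K_{k_0})$. Second, $v_{i,\kappa}$ is normal to a half-space $B_{i,\kappa}$ determined by a unit vector within $\eta$ of $\nu_i$. We also require that the vectors $g_sv_{i_s,\kappa_s}$ have non-zero Gram determinant, for any at most four distinct indices $(i_s,\kappa_s)$ and any $g_s\in\Phi$. This only excludes a proper algebraic subset.

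For a frame $g$ put $B(g,i)=gB_{i,gK_k}$. Its \emph{label} is $\alpha=(i,gK_{k_0})$, and its \emph{base point} is that of $g\nu_i$. Its normal vector $gv_{i,gK_k}$ lies in $\cO_\alpha$. Distinct $(g,i)$ with base points at distance at most $100$ have distinct labels.

\smallskip
\emph{The arrangement of a pair.} Given $(\Gamma,C)$, \emph{select} $B(g,i)$ if $g\nu_i$ is within $\eta$ of an outer unit normal of the hypersurface $d(\cdot,C)=10$. The selected half-spaces form finitely many $\Gamma$-orbits. If $\eta$ is small enough, they have the following properties.

They are at distance at least $9$ from $C$, and they miss $L(\Gamma)$. Their interiors cover $\Omega(\Gamma)$, by \textbf{(F1)}, as every point of $\Omega(\Gamma)$ is the endpoint of an outer normal ray. Each projects to a subset of $C$ of diameter less than $1$, so two of them that meet have base points at distance at most $25$.

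Hence each selected half-space meets boundedly many others. The condition on Gram determinants shows that at most three of their spheres pass through a point, and that they do so transversally. The spheres thus divide $\Omega(\Gamma)$ into connected \emph{strata}, called vertices, edges, faces and cells. Each stratum lies in the interior of a selected half-space, and $\Gamma$ permutes the strata freely, with finitely many orbits.

To a stratum we attach the set of selected $(g,i)$ whose spheres meet its closure. Their labels are distinct. Two strata, possibly of different pairs, have the same \emph{type} if an element of $G(\Q)\cap K_k$ takes one to the other and matches the attached sets by left multiplication. Such an element preserves labels, so it is unique. It also matches the types of all strata in the closures.

By \textbf{(F2)}, up to $G(\Q)\cap K_k$ there are only finitely many configurations of selected half-spaces with base points in a set of given diameter. In particular, there are finitely many types. Let $t$ be the number of types of cells, and let
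\[
\tau(\Gamma,C)\in\Z^t
\]
count the $\Gamma$-orbits of cells of each type. Write $|\cdot|$ for the $\ell^1$-norm.

A selected half-space $B(g,i)$ contains boundedly many cells. The unit ball about $go$ lies within $r_1=r_0+12$ of $\partial C$, and these balls have bounded overlap. Therefore
\begin{equation}\label{eq:count}
|\tau(\Gamma,C)|\le c_0\vol\bigl(\{x: d(x,\partial C)\le r_1\}/\Gamma\bigr),
\end{equation}
with $c_0$ independent of the pair.

\subsection{Mirrors along the edges}\label{sec:mirrors}
We attach small half-spaces to vertices, then to edges, then to faces. Each choice is made for one model stratum of each type and transported to all strata of that type. Each new half-space is required to lie inside a selected one. Consequently, the disjointness conditions below involve only finitely many configurations, over all pairs $(\Gamma,C)$. They can all be met by making the half-spaces small enough at each stage.

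\smallskip
\emph{Vertices.} The normals of the three spheres through a vertex span a positive definite rational subspace $E$, which lies in $\cU_3$ by \textbf{(P3)}. The vertex is an isotropic line of $E^\perp\otimes\R$. By \textbf{(P2)} and weak approximation, $E^\perp$ contains positive rational lines from $\cU$ arbitrarily close to it. Such a line gives a small half-space around the vertex, orthogonal to the three spheres. We choose these half-spaces to be pairwise disjoint and to meet no other spheres.

\smallskip
\emph{Edges.} An edge lies on the circle cut out by two spheres, whose normals span some $E\in\cU_2$. Half-spaces orthogonal to both spheres correspond to intervals on this circle, and their normals lie in $E^\perp$. Let $I_0$ and $I_{2m}$ be the intervals already attached to the two ends of the edge. Between them choose, in order, disjoint short intervals $I_2,I_4,\dots,I_{2m-2}$ that leave short gaps. By \textbf{(P2)} and weak approximation we may take $m$ even, and the normal of $I_{2j}$ rational, in $\cU$ for even $j$ and in $\cU'$ for odd $j$.

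Let $I_{2j+1}$ be the interval that covers the gap between $I_{2j}$ and $I_{2j+2}$ and is orthogonal to both. Its normal is rational, and good by \textbf{(P1)}. In a coordinate on the circle with $I_{2j}=[-\infty,0]$ and $I_{2j+2}=[a,b]$, we have $I_{2j+1}=[-\sqrt{ab},\sqrt{ab}]$. This shows that the new intervals are short, and that non-consecutive members of $I_0,I_1,\dots,I_{2m}$ are disjoint. If the edge is a whole circle, we use a cyclic chain of the same kind.

We make the new half-spaces so small that they meet no sphere except the two containing the edge, and no vertex or edge half-space except their neighbours in the chain.

The boundaries of the vertex and edge half-spaces are called \emph{mirrors}. They form a $\Gamma$-invariant right-angled family. Let $Q$ be its chamber containing $C$. It contains no point of an edge or a vertex. The half-space of a mirror meets only those strata whose closure contains its vertex or edge.

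\smallskip
\emph{Faces.} Let $\varphi$ be a face on the sphere of a hyperplane $S$. Let $V_1,\dots,V_q$ be the mirrors of the vertices and edges in the closure of $\varphi$, and let $P_\varphi\supset Q$ be their chamber. The set $\varphi\cap P_\varphi=\varphi\cap Q$ is compact. Cover it by finitely many small open half-spaces orthogonal to $S$, each meeting it, and let $O_\varphi$ be their union.

We require that the closures of the sets $O_\varphi$ be pairwise disjoint, and that the closure of $O_\varphi$ meet no other sphere and no half-space of a mirror other than $V_1,\dots,V_q$. We also require that the convex set
\[
Q'=Q\sm\bigcup_\varphi O_\varphi
\]
still have a facet in every mirror. The ideal points of $S$ in the closure of $O_\varphi$ lie in $\varphi$, so $\partial O_\varphi$ contains no ideal point of $P_\varphi\cap S$. Thus Lemma~\ref{lem:plug} applies to $S$, $P_\varphi$ and $O_\varphi$.

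\subsection{Proof of Theorem~\ref{th:ends}}
By Lemma~\ref{lem:piece}, the theorem follows from the next statement. It will matter that the vectors $\tau(\Gamma,C)$ have already been defined, and do not depend on the finite set of pairs given here.

\begin{prop}\label{prop:ends}
Let a finite set of pairs be given. There are closed M\"obius $3$-orbifolds $\Sigma_1,\dots,\Sigma_t$, possibly disconnected, and for every pair $(\Gamma,C)$ a connected piece $\cN(\Gamma,C)$, such that:
\begin{itemize}
\item[(a)] $\partial_\infty\cN(\Gamma,C)$ is the disjoint union of copies of $\Sigma_1,\dots,\Sigma_t$, with multiplicities given by $\tau(\Gamma,C)$;
\item[(b)] a neighbourhood of $C/\Gamma$ in $\HH^4/\Gamma$ embeds in $\cN(\Gamma,C)$, and $C/\Gamma$ lies in the convex core;
\item[(c)] for the given pairs, the transition maps of $\cN(\Gamma,C)$ lie in $\Lambda$.
\end{itemize}
\end{prop}
\begin{proof}
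Take one face from each orbit of faces of each given pair. These faces are the images of their models under finitely many elements $g\in G(\Q)$. Let $\Lambda'$ be the intersection of $\Lambda$ with the groups $g^{-1}\Lambda g$. It has finite index in $\Lambda$. Apply Lemma~\ref{lem:plug} with this $\Lambda'$ once to every model face. By transport we obtain $\Pi_\varphi$ and $\Pi_\varphi^\pm$ for every face $\varphi$ of every pair.

By Lemma~\ref{lem:chamber}, $(Q\sm L(\Gamma))/\Gamma$ is a piece. The closure of $Q\cap O_\varphi$ embeds in it, and near this set $Q$ agrees with $P_\varphi$. For each orbit of faces, replace $Q\cap O_\varphi$ by $\Pi_\varphi$, using the identification near $\partial O_\varphi$. The result is a piece $\cN(\Gamma,C)$. It is connected, since $Q'$ is convex and the pieces of Lemma~\ref{lem:plug} are connected. It satisfies (c) by the choice of $\Lambda'$.

Every ideal point of $Q'\sm L(\Gamma)$ lies in a cell. For a cell $A$, let $\Sigma_A$ be the union of $A\cap Q'$ and of the sets $\Pi_\varphi^\pm$, where $\varphi$ runs over the faces of $A$ and the sign is the side of $\varphi$ on which $A$ lies. By Lemma~\ref{lem:plug} the sets $\Sigma_A$, one for each orbit of cells, partition $\partial_\infty\cN(\Gamma,C)$ into open subsets. So each is a closed orbifold. It is built from $A$ and the choices made for the strata in the closure of $A$, so it depends only on the type of $A$. This proves (a).

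The first claim of (b) holds because $Q'$ contains the $8$-neighbourhood of $C$. For the second, develop the piece so that $Q'$ is mapped identically. Its group $\Delta$ then contains $\Gamma$ and the reflections in all mirrors. Seen from $x\in C$, every selected half-space has angular diameter less than $1/100$. A point of $\Omega(\Gamma)$ lies in a selected half-space that is maximal under inclusion. Its sphere is covered by the interiors of other selected half-spaces, and by maximality not by a single one. So it crosses another sphere and carries an edge. The chain along this edge has two disjoint half-spaces, and the product of the two reflections has a fixed point in each. Thus $L(\Delta)$ is $1/10$-dense in the visual sphere of $x$, and $x$ lies in its convex hull.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

\subsection{Convex sets with small boundary}
The next proposition provides the room for the cavities.

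\begin{prop}\label{prop:host}
Let $\cN$ be a connected piece with transition maps in $\Lambda$, let $N\subset\cN^\circ$ be compact, and let $\varepsilon>0$. There are an integer $h\ge1$ and finitely many pairs $(\Gamma_\beta,C_\beta)$ with
\[
\sum_\beta|\tau(\Gamma_\beta,C_\beta)|\le\varepsilon h
\]
and the following property. The interior of $\bigsqcup C_\beta/\Gamma_\beta$ can be cut along a compact union of totally geodesic hypersurfaces, whose lifts are right-angled, so that the result contains $h$ disjoint open subsets isomorphic to a neighbourhood of $N$ in $\cN^\circ$.
\end{prop}
\begin{proof}
In this proof we discard ideal points. Write $\cN^\circ=Q/H$ with $H\subset\Lambda$, as in Lemma~\ref{lem:piece}. Let $Y_1,\dots,Y_q$ be hyperplanes representing the $H$-orbits of walls of $Q$, with stabilisers $H_1,\dots,H_q$ in $\Lambda$. Let $Y_0$ be a closed convex set on which $H_0=H$ acts cocompactly, large enough to meet all these walls and to contain the preimage of $N$ in its interior. Put $Y=H\cdot(Y_0\cup\dots\cup Y_q)$.

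The set $Y$ has compact image in $\HH^4/\Lambda$. Any two of its points are joined in $Y$ by at most three geodesic segments, so the geodesic between them stays boundedly close to $Y$. Hence there is a $\Lambda$-invariant family of disjoint closed horoballs, one at each cusp, that miss all such geodesics. Shrinking them, we may assume that a member of $\cW$ meets a horoball only if it passes through its centre. The complement of their interiors is the \emph{thick part}.

\smallskip
\emph{Step 1: a finite cover.} For one cusp in each $\Lambda$-orbit, take three pairwise orthogonal members $W$ of $\cW$ through it. For each $W$, choose a translation $t\in\Lambda$ at this cusp so long that every geodesic from $W$ to $t^jW$, $j\ge1$, enters the horoball. Then
\begin{equation}\label{eq:far}
gW\text{ and }gt^jW\text{ do not both meet }Y,\qquad g\in\Lambda,\ j\ge1.
\end{equation}
Let $\Lambda_W$ be the stabiliser of $W$ in $\Lambda$, a geometrically finite group. For $0\le b,b'\le q$ put
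\[
E_b=\{g\in\Lambda: gW\cap Y_b\ne\varnothing\},\qquad E_{bb'}=\{g\in\Lambda: gY_{b'}\cap Y_b\ne\varnothing\}.
\]
By cocompactness these are finite unions of double cosets $H_bg\Lambda_W$ and $H_bgH_{b'}$, respectively. By \eqref{eq:far}, $t^j\notin E_b^{-1}HE_b$. The sets $E_b^{-1}HE_b$ and $H_bHH_{b'}$ are finite unions of translates of products of geometrically finite subgroups. So Theorem~\ref{th:sep} gives a normal subgroup $\Lambda''\subset\Lambda$ of finite index such that, with $\Lambda_1=H\Lambda''$,
\begin{align}
E_{bb'}\cap\Lambda_1&\subset H_bHH_{b'},\label{eq:sep1}\\
t^j&\notin\Lambda''E_b^{-1}HE_b\qquad(1\le j\le q+1),\label{eq:sep2}
\end{align}
for all $b,b'$ and all the chosen $W$. Put $M_1=\HH^4/\Lambda_1$.

For $b=b'=0$, \eqref{eq:sep1} says that $Y_0/H$ embeds in $M_1$. For $b=0<b'$, it says that a $\Lambda_1$-translate of a wall of $Q$ that meets $Y_0$ is again a wall of $Q$. For $b,b'>0$, it says that two such translates that meet are congruent to two walls of $Q$, so they are equal or orthogonal. Thus, if we cut $M_1$ along the compact images of $Y_1,\dots,Y_q$, the result contains the neighbourhood $(Q\cap\operatorname{int}Y_0)/H$ of $N$.

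Next, $gW$ meets $\Lambda_1Y_b$ exactly when $g\in\Lambda''HE_b$. By \eqref{eq:sep2}, at most one of the $q+2$ hyperplanes $gW,gtW,\dots,gt^{q+1}W$ does so for each $b$. Hence one of them misses $\Lambda_1Y$. Let $\cW_1,\dots,\cW_s$ be the $\Lambda_1$-orbits in $\cW$ whose members miss $\Lambda_1Y$. We have shown that \emph{every cusp lies on three pairwise orthogonal hyperplanes from these orbits}.

\smallskip
\emph{Step 2: cutting the cusps.} By \eqref{eq:W} there is a locally constant integer function $x_j$ on the complement of the members of $\cW_j$ that grows by $1$ whenever a member is crossed in the positive direction. We have $x_j\circ\gamma=x_j+\theta_j(\gamma)$ for a homomorphism $\theta_j\colon\Lambda_1\to\Z$. By \eqref{eq:W} again, $\theta_j$ is non-zero on a translation that moves a member of $\cW_j$ through its fixed cusp. So $\theta_j\ne0$.

For a large integer $R$, let $\Lambda_R$ be the common kernel of the $\theta_j$ modulo $R$. Let $h$ be the degree of $M_R=\HH^4/\Lambda_R$ over $M_1$. Call a member of $\cW_j$ a \emph{cut} if $x_j\equiv0\pmod R$ immediately on its positive side. The set of cuts is $\Lambda_R$-invariant. For a chamber $D$ of this set, let $\Gamma_D$ be its stabiliser in $\Lambda_R$, and let $C_D\subset D$ be the closed convex hull of the thick part of $D$. Every chamber meets the thick part, so there are finitely many $\Lambda_R$-orbits of chambers.

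Below, constants do not depend on $R$. Take an upper half-space model in which a given horoball consists of the points of height at least $1$. Consecutive vertical cuts from one orbit $\cW_j$ are at Euclidean distance between $R/c$ and $cR$. There are vertical cuts in three orthogonal directions. So the thick part of any chamber lies in a Euclidean half-ball of radius $c'R$, which is hyperbolically convex. Therefore
\begin{equation}\label{eq:height}
C_D\text{ has height at most }c'R\text{ in every horoball.}
\end{equation}
In particular $C_D/\Gamma_D$ is compact. Our pairs are the $(\Gamma_D,C_D)$, one for each orbit of chambers.

The functions $x_j$ are constant on each component of $\Lambda_1Y$. So a small neighbourhood of the image of $Y$ in $M_1$ lifts to $h$ disjoint copies in $M_R$. These miss the cuts and the horoballs, and thus lie in the interior of $\bigsqcup C_D/\Gamma_D$. By Step~1 they give the required $h$ copies of a neighbourhood of $N$.

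\smallskip
\emph{Step 3: counting cells.} Let $m(x)$ be the number of chambers $D$ with $d(x,\partial C_D)\le r_1$. By \eqref{eq:count}, it remains to show that
\[
\frac1h\int_{M_R}m\longrightarrow0\qquad\text{as }R\to\infty.
\]

First, $m$ is bounded independently of $R$. Indeed, if the ball of radius $r_1$ about $x$ meets the thick part, it meets boundedly many members of $\cW$. If it lies in a horoball and $m(x)>0$, then by \eqref{eq:height} its Euclidean diameter is $O(R)$, so it meets boundedly many cuts.

Now fix a compact set $M'\subset M_1$. There is $\rho>r_1$ such that, for every $x$ over $M'$, the ball of radius $r_1+1$ about $x$ lies in the convex hull of the thick points within $\rho$ of $x$. So $m(x)=0$ unless a cut passes within $\rho$ of $x$. Only boundedly many members of $\cW_1,\dots,\cW_s$ pass that close. As $\theta_j\ne0$, each of them is taken to a cut by a proportion $O(1/R)$ of the elements of $\Lambda_1/\Lambda_R$. Hence $m$ vanishes at all but $O(h/R)$ of the preimages of any point of $M'$. The upper limit in question is thus at most a constant times $\vol(M_1\sm M')$, which is arbitrarily small.
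\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Let $\Gamma_0$ be the intersection of the given convex cocompact group with $\Lambda$. Complete it to a pair $(\Gamma_0,C_0)$, with vector $\tau_0$. Choose pairs $(\Gamma_i,C_i)$, $1\le i\le e$, whose vectors $\tau_1,\dots,\tau_e$ form a basis of the rational span of \emph{all} the vectors $\tau(\Gamma,C)$. There is $c>0$ such that any vector $\tau$ in this span has coordinates at most $c|\tau|$ in absolute value.

Apply Proposition~\ref{prop:ends} with these $e$ pairs as the given ones. Let $N(\Gamma,C)$ denote the truncation of $\cN(\Gamma,C)$, and put $N_i=N(\Gamma_i,C_i)$. By part (c), Proposition~\ref{prop:host} applies to $N_i\subset\cN(\Gamma_i,C_i)$ for each $i\ge1$. We use it with $\varepsilon=1/(2ce)$. By repeating the resulting families of pairs, we may assume that $h$ is the same for all $i$ and that $h\ge2c|\tau_0|$.

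Let $Z$ be the disjoint union of $N_0$ and of the $N(\Gamma_\beta,C_\beta)$ over all $e$ families. The sum $\tau$ of the corresponding vectors satisfies $|\tau|\le|\tau_0|+e\varepsilon h\le h/c$. Hence
\[
\tau=\sum_{i=1}^eb_i\tau_i,\qquad b_i\in\Q,\quad|b_i|\le h.
\]
Taking several copies of $Z$ multiplies $\tau$, $b_i$ and $h$ by the same number, so we may assume that $b_i\in\Z$.

By Proposition~\ref{prop:ends}(b), the sets $C_\beta/\Gamma_\beta$ lie in $Z$, away from its mirrors and its truncating hypersurfaces. Cut $Z$ along the hypersurfaces of Proposition~\ref{prop:host}, and declare the new boundary to be mirrors. The result contains $h$ copies of a neighbourhood of $N_i$ for each $i\ge1$, all disjoint. If $b_i>0$, remove the interiors of $b_i$ of these copies of $N_i$. If $b_i<0$, add $|b_i|$ copies of $N_i$ as new components. Call the resulting compact space $Z'$.

Apart from mirrors, the boundary of $Z'$ consists of hypersurfaces that truncate ends of pieces. Along some of them $Z'$ occupies the side of the convex core. By Proposition~\ref{prop:ends}(a), these correspond to $\Sigma_1,\dots,\Sigma_t$ with multiplicities
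\[
\tau+\sum_{b_i<0}|b_i|\tau_i.
\]
Along the others, which bound the cavities, $Z'$ occupies the opposite side. These have multiplicities
\[
\sum_{b_i>0}b_i\tau_i.
\]
The two vectors are equal. By \eqref{eq:ends}, we can therefore pair the hypersurfaces of the two kinds by isomorphisms of two-sided neighbourhoods, and glue.

We obtain a piece without ideal points. By Lemma~\ref{lem:piece}, its component containing $N_0$ is a compact orbifold $\HH^4/\Delta$ with $\Delta\subset G(\Q)$. As $N_0$ contains $C_0/\Gamma_0$, a $G(\Q)$-conjugate of $\Delta$ contains $\Gamma_0$. \qed

\subsection{Proof of Corollary~\ref{cor}}
A lattice in $G(\Q)$ has adjoint trace field $\Q$ and the same ambient algebraic group as $G(\Z)$, and both are commensurability invariants \cite{Vin71}. If it is arithmetic, it is thus commensurable with $G(\Z)$ and is not cocompact. So all cocompact lattices in $G(\Q)$ are properly quasi-arithmetic.

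By \cite{BFMS}, a non-arithmetic hyperbolic $4$-manifold contains only finitely many closed immersed totally geodesic hypersurfaces. If our lattices formed finitely many commensurability classes, then so would the hypersurfaces in their quotients. But Theorem~\ref{th:main} applies to the stabiliser in $G(\Z)$ of any anisotropic hyperplane $v^\perp$. By weak approximation, $f(v)$ takes infinitely many values modulo squares on good rational vectors of positive norm. So does the discriminant of the quaternary form $f|_{v^\perp}$, which is a commensurability invariant of the hypersurface. This is a contradiction.

Finally, Selberg's lemma gives torsion-free orientation-preserving subgroups of finite index, and hence closed manifolds. \qed

\section{Some open questions}\label{sec:open}

\begin{quest}
Does $G(\Q)$ contain a cocompact lattice for $n\ge5$?
\end{quest}

The proof uses anisotropic hyperplanes in two ways. Their spheres form the barrier in Lemma~\ref{lem:plug}, and their compact quotients can be avoided by the cuts in Proposition~\ref{prop:host}. For $n\ge5$ there are no such hyperplanes.

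\begin{quest}
Does Theorem~\ref{th:main} hold for every rational form of signature $(4,1)$?
\end{quest}

Every such form has Witt index $1$ at some prime. The condition $p\not\equiv1\pmod4$ served only to produce three pairwise orthogonal anisotropic hyperplanes.

\begin{quest}[cf.~{\cite[Question~7.3]{BK}}]
For $n=4$, can a cocompact lattice in $G(\Q)$ be generated by reflections? How small can the covolume of a cocompact lattice in $G(\Q)$ be?
\end{quest}

Our construction relies on separability and gives no useful bound on the volume.

\begin{thebibliography}{99}

\bibitem{Ag06} I.~Agol, \emph{Systoles of hyperbolic $4$-manifolds}, arXiv:math/0612290.

\bibitem{Ag13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{BFMS} U.~Bader, D.~Fisher, N.~Miller, M.~Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. \textbf{193} (2021), 837--861.

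\bibitem{BT} M.~Belolipetsky, S.~Thomson, \emph{Systoles of hyperbolic manifolds}, Algebr. Geom. Topol. \textbf{11} (2011), 1455--1469.

\bibitem{BHW} N.~Bergeron, F.~Haglund, D.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. \textbf{83} (2011), 431--448.

\bibitem{BDR} N.~Bogachev, S.~Douba, J.~Raimbault, \emph{Infinitely many commensurability classes of compact Coxeter polyhedra in $\HH^4$ and $\HH^5$}, arXiv:2309.07691.

\bibitem{BK} N.~Bogachev, A.~Kolpakov, \emph{On faces of quasi-arithmetic Coxeter polytopes}, arXiv:2002.11445.

\bibitem{BHC} A.~Borel, Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. \textbf{75} (1962), 485--535.

\bibitem{Bow} B.~Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. \textbf{113} (1993), 245--317.

\bibitem{Cal} D.~Calegari, \emph{Faces of the scl norm ball}, Geom. Topol. \textbf{13} (2009), 1313--1336.

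\bibitem{DK} E.~Dotti, A.~Kolpakov, \emph{Infinitely many quasi-arithmetic maximal reflection groups}, arXiv:2109.03316.

\bibitem{Em} V.~Emery, \emph{On volumes of quasi-arithmetic hyperbolic lattices}, Selecta Math. \textbf{23} (2017), 2849--2862.

\bibitem{Git} R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra \textbf{217} (1999), 65--72.

\bibitem{GLT} M.~Gromov, H.~B.~Lawson, W.~Thurston, \emph{Hyperbolic $4$-manifolds and conformally flat $3$-manifolds}, Publ. Math. IH\'ES \textbf{68} (1988), 27--45.

\bibitem{GPS} M.~Gromov, I.~Piatetski-Shapiro, \emph{Non-arithmetic groups in Lobachevsky spaces}, Publ. Math. IH\'ES \textbf{66} (1987), 93--103.

\bibitem{Hru} G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. \textbf{10} (2010), 1807--1856.

\bibitem{Kap} M.~Kapovich, \emph{Conformally flat metrics on $4$-manifolds}, J. Differential Geom. \textbf{66} (2004), 289--301.

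\bibitem{Kol} A.~Kolpakov, \emph{Non-pseudo-arithmetic hyperbolic $4$-manifolds}, arXiv:2611.05795.

\bibitem{MM} A.~Minasyan, L.~Mineh, \emph{Quasiconvexity of virtual joins and separability of products in relatively hyperbolic groups}, arXiv:2207.03362.

\bibitem{MT} G.~D.~Mostow, T.~Tamagawa, \emph{On the compactness of arithmetically defined homogeneous spaces}, Ann. of Math. \textbf{76} (1962), 446--463.

\bibitem{Rat} J.~Ratcliffe, \emph{Foundations of Hyperbolic Manifolds}, 2nd ed., Springer, 2006.

\bibitem{Vin67} \`E.~B.~Vinberg, \emph{Discrete groups generated by reflections in Lobachevskii spaces}, Mat. Sb. \textbf{72} (1967), 471--488.

\bibitem{Vin71} \`E.~B.~Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{35} (1971), 45--55.

\bibitem{Vin12} \`E.~B.~Vinberg, \emph{Some examples of Fuchsian groups sitting in $\mathrm{SL}_2(\Q)$}, preprint, Universit\"at Bielefeld, 2012.

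\end{thebibliography}

\end{document}
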